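\documentclass[a4paper,UKenglish,cleveref,autoref,thm-restate]{lipics-v2021}

\hideLIPIcs
\nolinenumbers
\usepackage{booktabs}

\newcommand{\eps}{\varepsilon}
\newcommand{\PathBFS}{\texttt{PathBFS}}
\newcommand{\KL}[2]{D(#1\,\|\,#2)}
\newcommand{\ra}{\mathbf{a}}
\newcommand{\rb}{\mathbf{b}}
\newcommand{\ru}{\mathbf{u}}
\newcommand{\rv}{\mathbf{v}}
\newcommand{\rw}{\mathbf{w}}

\title{On Linear-Size Reachability Preservers and Tripod Packing}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Linear-Size Reachability Preservers and Tripod Packing}
\authorrunning{Claude}
\Copyright{Claude}

\begin{document}

\maketitle

\begin{abstract}
Reachability between $p$ given node pairs of an $n$-node directed graph can be preserved with $O(n)$ edges when $p=O(n^{1/2})$, and in general it cannot when $p=\omega(n^{2/3})$.
Whether linear size is achievable for polynomially more than $n^{1/2}$ pairs has been open since the work of Abboud and Bodwin (SODA '18).

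We show that it is: there is always a preserver with $2n+O(p^{2-\eps})$ edges, where $\eps>0$ is an absolute constant.
The coefficient $2$ is optimal.
The same theorem gives a power saving for Stein's \emph{tripod packing} problem: a $2$-comparable subset of $[M]^3$ has size $O(M^{2-\eps})$.
This answers a question left open by Gowers and Long, and improves the bound $M^2/2^{\Omega(\log^* M)}$ from the triangle removal lemma.

The proof adapts the $\PathBFS$ primitive that Bodwin and Samborska used to compute shortcut sets with low communication.
We label each node by the last point of a random walk that reaches it, and show that in a nearly quadratic bridge-free path system, three such labels would form a two-dimensional coordinate system.
A staircase argument then shows that no such coordinate system exists.
\end{abstract}

\section{Introduction}

This paper concerns \emph{reachability preservers}, a basic kind of sparsifier for directed graphs:

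\begin{definition}[Reachability Preservers \cite{AB18}]
Let $G=(V,E)$ be a directed graph and let $P\subseteq V\times V$ be a set of demand pairs.
A subgraph of $G$ is a reachability preserver of $(G,P)$ if it contains an $s\leadsto t$ path for every $(s,t)\in P$ for which $G$ does.
\end{definition}

The extremal question is how many edges are needed in the worst case, as a function of $n=|V|$ and $p=|P|$.
Upper bounds are used in approximation algorithms for directed Steiner problems \cite{AB18}, and the lower bound graphs are closely related to those for shortcut sets \cite{Hesse03,HP18}.
Table \ref{tbl:prior} lists the earlier bounds.

\begin{table}[htbp]
\begin{center}
\begin{tabular}{lll}
\toprule
\textbf{Preserver size} & \textbf{Linear up to $p=$} & \textbf{Citation}\\
\midrule
$O(n+n^{2/3}p^{2/3})$ & $n^{1/2}$ & \cite{AB18}\\
$O(n+n^{3/4}p^{1/2}+n^{5/8}p^{11/16})$ & $n^{1/2}$ & \cite{BHT23}\\
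$O(n+p^2/2^{\Omega(\log^* p)})$ & $n^{1/2}\cdot 2^{\Omega(\log^* n)}$ & via \cite{RS78,Fox11} (see also \cite{BHT23})\\
\midrule
$\Omega(n^{2/(d+1)}p^{(d-1)/d})$, integer $d\ge 2$ & $n^{2/3}$ (at $d=2$) & \cite{AB18}\\
\bottomrule
\end{tabular}
\end{center}
\caption{\label{tbl:prior} Earlier upper and lower bounds on the worst-case size of a reachability preserver.}
\end{table}

A natural benchmark is the largest $p$ for which $O(n)$ edges always suffice.
The table places this threshold between $n^{1/2}$ and $n^{2/3}$, and none of the upper bounds moves the exponent $1/2$.
For \emph{distance} preservers that exponent is correct, even in undirected unweighted graphs \cite{CE06}.

The same barrier appears in an older problem.
Two triples of integers are \emph{$2$-comparable} if one is strictly smaller than the other in at least two coordinates.
Let $T(M)$ be the largest size of a set of pairwise $2$-comparable triples in $[M]^3$.
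Estimating $T(M)$ is Stein's tripod packing problem, also known as the monotonic matrix problem \cite{Stein67,HS84,Stein95}.
Trivially $T(M)\le M^2$, and the best bounds we are aware of are as follows.

\begin{theorem}[\cite{GL21} and \cite{Tiskin07,Loh15,Fox11}, respectively]\label{thm:prior}
$\Omega(M^{1.546})\le T(M)\le M^2/2^{\Omega(\log^* M)}$.
\end{theorem}

Gowers and Long \cite{GL21} proved a bound of $M^{2-\eps}$ for \emph{$2$-increasing sequences}, the special case in which the relation ``smaller in two coordinates'' is a linear order on the set.
They left open whether $T(M)$ itself admits a power saving.

\subsection{Our Results}

Both problems reduce to a question about systems of unique paths.
A \emph{path system} $S=(V,\Pi)$ is a multiset $\Pi$ of sequences of distinct nodes of $V$, called paths.
Its size is $\|S\|=\sum_{\pi\in\Pi}|\pi|$, where $|\pi|$ counts nodes.
Let $G_S$ be the directed multigraph with one edge for each consecutive pair of nodes on each path.
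We call $S$ \emph{bridge-free} if $G_S$ is acyclic and, whenever $u$ precedes $v$ on a path $\pi\in\Pi$, the subpath $\pi[u,v]$ is the only $u\leadsto v$ path in $G_S$.
These are the acyclic systems of infinite bridge girth studied in \cite{BHT23}.

\begin{theorem}[Main Result, Path Systems]\label{thm:main}
There is an absolute constant $\eps>0$ such that every bridge-free path system with $n$ nodes and $p$ paths has size at most
$$2n+O(p^{2-\eps}).$$
\end{theorem}

Short reductions, given in Appendix \ref{sec:reds}, yield the next two theorems with the same $\eps$.

\begin{theorem}[Main Result, Preservers]\label{thm:pres}
For every $n$-node directed graph and every set of $p$ demand pairs, there is a reachability preserver with at most $2n+O(p^{2-\eps})$ edges.
In particular, $(2+o(1))n$ edges suffice whenever $p\le n^{1/2+\eps/4}$.
\end{theorem}

\begin{theorem}[Main Result, Tripods]\label{thm:tripod}
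$T(M)=O(M^{2-\eps})$.
\end{theorem}

To see that the coefficient $2$ cannot be lowered, direct the $\sqrt n\times\sqrt n$ grid upward and rightward, and demand the two ends of each row and each column.
These $2\sqrt n$ pairs need all $2n-2\sqrt n$ edges.

Our proof is effective, but the value of $\eps$ that it gives is extremely small.
It shows that the exponents $1/2$ and $2$ are not the true ones.
It does not determine the true exponent in either problem.

\subsection{Other Related Work}

Our starting point is the recent paper of Bodwin and Samborska \cite{BS26} on the communication complexity of shortcut sets.
Their upper bound uses a procedure called $\PathBFS$, and their lower bound uses known constructions of bridge-free path systems.
We use the idea behind the former to limit the size of the latter.
Labels recording the first reachable node of a path also appear in the work of Kogan and Parter \cite{KP22}, and partitioning a graph by reachability from random pivots is central to \cite{JLS19}.

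Bodwin, Hoppenworth, and Trabelsi \cite{BHT23} showed that the extremal problems for reachability preservers and for infinite bridge girth are equivalent up to constant factors.
Our proof of Theorem \ref{thm:pres} from Theorem \ref{thm:main} follows that reduction and keeps track of the constant.
Loh \cite{Loh15} related $2$-increasing sequences to longest-path labels in edge-colored tournaments.
Tripod packing is also equivalent to a Tur\'an-type problem for triangles on a convex point set \cite{ADMOS19}.

Several of our tools come from elsewhere.
Gowers and Long \cite{GL21} argue by induction on subconfigurations, and our extremal distribution plays a similar role.
The passage from an entropy extremizer to an inequality between divergences is the usual duality for Brascamp--Lieb inequalities \cite{CCE09}.
Studying the optimizer of an entropy functional is also the strategy of \cite{GGMT25}.
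Choosing a dyadic scale by pigeonholing entropy increments is standard; see, e.g., \cite{Hochman14}.

\section{Technical Overview}

After splitting nodes, we may assume that each node lies on at most three paths.
The task is then to show that only $O(p^{2-\eps})$ nodes lie on exactly three.
We call these \emph{triple nodes}.

\subsection{The Simple $o(p^2)$ Bound}

Two paths of a bridge-free system share at most one node, so there are $O(p^2)$ triple nodes.
Also, three paths cannot meet pairwise in three distinct nodes, because two of them would form a detour around the third.
The theorem of Ruzsa and Szemer\'edi \cite{RS78} therefore improves the count to $o(p^2)$.

These two properties cannot give a power saving, since there are set systems with $p^{2-o(1)}$ triples that satisfy both \cite{RS78}.
We must use the order of the nodes along the paths.

\subsection{Key Ideas for an $O(p^{2-\eps})$ Bound}

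The guiding picture is that a system with nearly $p^2$ triple nodes should look two-dimensional, like the grid.
A planar cone has only two extreme directions.
Of three paths through a node, one should therefore lie between the other two, and a staircase made from those two should bypass it.
The difficulty is that the system comes with no geometry, and its density may be as low as $p^{-\eps}$.

\subparagraph*{Forward steps that spread out.}
We first choose a distribution on triple nodes that maximizes an entropic measure of density.
Maximality implies that a random walk along the paths spreads quickly.
For any large constant $N$, we obtain a stationary random step that moves forward with probability $1-1/N$, and whose endpoint is spread over a set of measure about $1/N^2$.
This is the sense in which the system is at most two-dimensional.

\subparagraph*{Coordinates from PathBFS.}
The $\PathBFS$ procedure of \cite{BS26} searches from the nodes $w_N,\dots,w_0$ of a path in the transitive closure, in this order, deleting what each search finds.
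The searches have disjoint outputs, which is why the whole path costs no more than one search.
The outputs are the level sets of the label
$$f(v)=\max\{k: w_k \text{ reaches } v\},$$
and this label never decreases along an edge.

In a bridge-free system, the label has a second property.
Suppose that on its way from $w_{k-1}$ to $w_k$, the path crosses a system path $\pi$ at a node $u$, and that $w_k$ is not on $\pi$.
Every later node of $\pi$ is reachable from $w_{k-1}$.
None is reachable from $w_k$, as that would give a detour around $\pi$.
So $f$ is \emph{constant} on the rest of $\pi$.

We apply this to a random walk of about $N$ forward steps.
Each of its $N$ level sets traps about a $1/N$ fraction of the paths in this way, so together they trap a constant fraction.
Three walks give three monotone labels $X,Y,Z$, each constant on one of the three paths through a node.

\subparagraph*{The staircase.}
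Maximality also forces the triples $(X,Y,Z)$ to occupy only $O(N^2)$ of the $N^3$ possible values, in the sense of entropy.
So $Z$ takes boundedly many values over a typical cell of the $(X,Y)$ grid.
Fix a value $z$, and consider the fraction of each cell in which $Z\le z$.
At a suitable scale, this fraction is nearly nonincreasing along rows and columns.
A path with $Z=z$ runs diagonally through the grid, and we can follow it with a staircase.
The fraction drops by a constant at each stair, which is impossible once there are enough stairs.

\section{Preliminaries}

Fix a bridge-free system $S$ with $p$ paths.
Write $u\preceq v$ if $u=v$ or $G_S$ has a $u\leadsto v$ path.
This is a partial order, and each system path is a chain in it.
We use two immediate consequences of the definition:
\begin{description}
\item[Linearity.] Two distinct paths of $S$ share at most one node.
\item[Convexity.] If $u\preceq w\preceq v$ and $u,v$ lie on a path $\pi\in\Pi$, then $w$ lies on $\pi$.
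\end{description}

Logarithms are base $2$.
We write $H$, $I$, and $D$ for entropy, mutual information, and Kullback--Leibler divergence.
We use the chain rule, the data processing inequality, and Pinsker's inequality in the form $\|\nu-\mu\|_1\le\sqrt{2\KL{\nu}{\mu}}$; see \cite{CT06}.
We also need the following standard fact.

\begin{lemma}\label{lem:rare}
If $\KL{\nu}{\mu}\le K$ and $\mu(E)\le\eta<1$, then $\nu(E)\le (K+1)/\log(1/\eta)$.
\end{lemma}
\begin{proof}
Data processing, applied to the indicator of $E$, gives $K\ge\nu(E)\log(1/\eta)-1$.
\end{proof}

We will often take $\mu$ to be uniform on a set of size $2^m$, in which case $\KL{\nu}{\mu}=m-H(\nu)$.

\section{Path System Upper Bound}

By Lemma \ref{lem:split} in the appendix, it is enough to bound the number of triple nodes.
For each triple node $v$, name its three paths $L_1(v),L_2(v),L_3(v)$ in any order.
For a distribution $\nu$ on triple nodes, let $\nu_i$ be the distribution of $L_i(\rv)$ when $\rv\sim\nu$.
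Given a parameter $\beta\in(3/2,2)$, define
$$\Phi(\nu)=\beta H(\nu)-\sum_{i=1}^3H(\nu_i),\qquad \Phi^*=\max_\nu\Phi(\nu).$$
We will show that $\Phi^*$ is bounded by an absolute constant when $\beta$ is close enough to $3/2$.
The argument goes through the following object.

\begin{definition}[Coordinate Systems]\label{def:coord}
A \emph{$(t,C)$-coordinate system} is a distribution $\nu$ on triple nodes, together with maps $X,Y,Z$ from the support of $\nu$ to $\{0,\dots,2^t-1\}$, with the following properties.
We regard $X,Y,Z,L_1,L_2,L_3$ as random variables under $\nu$.
\begin{enumerate}[(1)]
\item $X$ is a function of $L_1$, $Y$ is a function of $L_2$, and $Z$ is a function of $L_3$.
\item Each of $X,Y,Z$ is nondecreasing with respect to $\preceq$.
\item Each of $X,Y,Z$ has entropy at least $t-C$.
\item Every function $Q$ of $(X,Y,Z)$ satisfies $3H(Q)\le 2\sum_{i=1}^3H(Q\mid L_i)+C$.
\end{enumerate}
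\end{definition}

\begin{lemma}\label{lem:exist}
Let $t_0\ge10$ be an integer, let $\eps=1/(100t_0)$, and let $\beta=3/2+\eps$.
If $\Phi^*\ge100t_0^2$, then $S$ has a $(t,2000)$-coordinate system for some $t>t_0$.
\end{lemma}

\begin{lemma}\label{lem:nonexist}
For every integer $C\ge1$ there is an integer $t_0\ge10$ such that no bridge-free system has a $(t,C)$-coordinate system with $t>t_0$.
\end{lemma}

Lemma \ref{lem:exist} is proved in Sections \ref{sec:extremal}--\ref{sec:pathbfs}, and Lemma \ref{lem:nonexist} in Section \ref{sec:stair}.
Together they give the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main} using Lemmas \ref{lem:exist} and \ref{lem:nonexist}]
Take $t_0$ from Lemma \ref{lem:nonexist} with $C=2000$, and define $\eps$ and $\beta$ as in Lemma \ref{lem:exist}.
Suppose there are $n_3\ge1$ triple nodes.
The two lemmas give $\Phi^*<100t_0^2$.
Evaluating $\Phi$ at the uniform distribution, we get
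$$\beta\log n_3-3\log p<100t_0^2.$$
Hence $n_3=O(p^{3/\beta})$, and $3/\beta=2-2\eps/\beta\le2-\eps$.
Lemma \ref{lem:split} completes the proof.
\end{proof}

\subsection{The Extremal Distribution}\label{sec:extremal}

Through the end of Section \ref{sec:pathbfs}, we assume the hypotheses of Lemma \ref{lem:exist}, and $\mu$ denotes a distribution with $\Phi(\mu)=\Phi^*$.

\begin{lemma}\label{lem:extremal}
The distribution $\mu$ has the following properties.
\begin{enumerate}[(a)]
\item If $\nu$ is supported within the support of $\mu$, then $\sum_i\KL{\nu_i}{\mu_i}\le\beta\KL{\nu}{\mu}$.
\item If $\rv\sim\mu$ and $R$ is jointly distributed with $\rv$, then $\sum_iI(R;L_i(\rv))\le\beta I(R;\rv)$.
\item The nodes of any one path have total $\mu$-measure at most $3\cdot2^{-\Phi^*}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $v$ in the support of $\mu$, let
$$\varphi(v)=-\beta\log\mu(v)+\sum_i\log\mu_i(L_i(v)).$$
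Up to an additive constant, this is the partial derivative of $\Phi$ with respect to $\mu(v)$.
Moving a little mass between two nodes of the support cannot increase $\Phi$, so $\varphi$ is constant on the support.
Its mean under $\mu$ is $\Phi^*$, so $\varphi\equiv\Phi^*$.

For $\nu$ as in (a), expanding the definitions gives
$$\Phi(\nu)=\mathbb{E}_\nu[\varphi]-\beta\KL{\nu}{\mu}+\sum_i\KL{\nu_i}{\mu_i}.$$
Since $\Phi(\nu)\le\Phi^*=\mathbb{E}_\nu[\varphi]$, part (a) follows.
For (b), apply (a) to the distribution of $\rv$ given each value of $R$, and average.

For (c), let $\pi$ be a path with $m=\mu_1(\pi)>0$.
Solving $\varphi(v)=\Phi^*$ for $\mu(v)$, and summing over the nodes of the support with $L_1(v)=\pi$, we get
$$m=\bigl(2^{-\Phi^*}m\bigr)^{1/\beta}\sum_{v}\bigl(\mu_2(L_2(v))\,\mu_3(L_3(v))\bigr)^{1/\beta}.$$
By linearity, the paths $L_2(v)$ in this sum are distinct, and so are the paths $L_3(v)$.
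As $1/\beta\ge1/2$, the Cauchy--Schwarz inequality bounds the sum by $1$.
Thus $m\le m^{\beta-1}\le2^{-\Phi^*}$.
The same bound holds for $\mu_2(\pi)$ and $\mu_3(\pi)$.
\end{proof}

\subsection{Forward Steps}\label{sec:steps}

For an integer $t\ge0$, a \emph{$t$-step} is a pair $(\ra,\rb)$ of random nodes, each with distribution $\mu$, such that $\Pr[\ra\not\preceq\rb]\le2^{-t}$.
Let $\iota(t)$ be the minimum of $I(\ra;\rb)$ over all $t$-steps.
The minimum exists by compactness, and the choice $\ra=\rb$ shows that $\iota(t)\le H(\mu)$.

\begin{lemma}\label{lem:steps}
There is an integer $t$ with $t_0<t\le2t_0$ such that $\iota(t)\le2t+5$ and $\iota(t)-\iota(t-1)\le5$.
\end{lemma}

\begin{proof}
Fix any $t\ge0$, let $\kappa=2^{-t-1}$, and let $(\ra,\rb)$ be an optimal $(t+1)$-step.
By Lemma \ref{lem:extremal}(b), there is an index $i$ such that $L=L_i(\rb)$ satisfies $I(\ra;L)\le q\cdot\iota(t+1)$, where $q=\beta/3$.

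We move $\rb$ a short random distance along $L$.
Given $L=\pi$, partition $[0,1)$ into intervals, one for each node $v$ with $L_i(v)=\pi$, arranged in path order and of length $\mu(v)/\mu_i(\pi)$.
Pick a uniform point in the interval of $\rb$, and add to it an independent uniform element of $[0,\kappa]$, modulo $1$.
Let $\rb'$ be the node whose interval contains the result.

Then $\rb'\sim\mu$ and $L_i(\rb')=L$.
We have $\rb\preceq\rb'$ unless the sum wraps around, which has probability at most $\kappa$.
So $(\ra,\rb')$ is a $t$-step.
Also, $\Pr[\rb'=v\mid\rb]\le\Pr[\rb'=v\mid L]/\kappa$ for every $v$, and hence $I(\rb;\rb'\mid L)\le t+1$.
It follows that
$$\iota(t)\le I(\ra;\rb')=I(\ra;L)+I(\ra;\rb'\mid L)\le q\cdot\iota(t+1)+t+1.$$
Since $\iota$ is bounded and $q<1$, iterating this inequality gives
$$\iota(t)\le\sum_{k\ge0}q^k(t+k+1)=\frac{t+1}{1-q}+\frac{q}{(1-q)^2}.$$
Here $q=1/2+\eps/3$ and $\eps=1/(100t_0)$, so the right side is at most $2t+5$ for all $t\le2t_0$.

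Finally, $\iota(2t_0)-\iota(t_0)\le4t_0+5\le5t_0$.
So one of the $t_0$ increments between these two values is at most $5$.
\end{proof}

\subsection{Construction of Coordinates using PathBFS Labels}\label{sec:pathbfs}

Fix $t$ from Lemma \ref{lem:steps}, fix an optimal $t$-step, and let $N=2^t$.

\subsubsection{The Random Walk}

For each $i\in\{1,2,3\}$, consider the following experiment.
\begin{enumerate}
\item Run a stationary Markov chain for $2N$ steps, in which each consecutive pair of states is distributed as the optimal $t$-step.
Let $W=(\rw_0,\dots,\rw_N)$ list its states at times $0,2,\dots,2N$.
\item Independently choose $J\in\{1,\dots,N\}$ uniformly.
Let $\ru$ be the state at time $2J-1$, and let $\pi=L_i(\ru)$.
\item Sample $\rv$ afresh from $\mu$ conditioned on $L_i(\rv)=\pi$.
\end{enumerate}
Both $\ru$ and $\rv$ have distribution $\mu$.
The experiment \emph{succeeds} if $\rw_{J-1}\preceq\ru\preceq\rw_J$ and neither $\rw_{J-1}$ nor $\rw_J$ lies on $\pi$.

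Call $k\in\{1,\dots,N\}$ a \emph{break} if $\rw_{k-1}\not\preceq\rw_k$, and let $\rho$ be the number of breaks in $\{1,\dots,J\}$.
The \emph{record} $R_i$ of the experiment consists of $W$, the number $\rho$, a bit indicating whether $\ru\preceq\rv$, and a bit indicating success.
It does not include $J$.

\begin{claim}\label{clm:success}
The experiment fails with probability at most $1/t$.
\end{claim}

\begin{claimproof}
Each of the two order relations fails with probability at most $2^{-t}$.
If $\ru$ and $\rw_J$ were independent, then by Lemma \ref{lem:extremal}(c), $\rw_J$ would lie on $\pi$ with probability at most $2^{2-\Phi^*}$.
Their mutual information is $\iota(t)\le4t_0+5$.
So by Lemma \ref{lem:rare}, the true probability is at most
$$\frac{4t_0+6}{100t_0^2-2}\le\frac1{20t_0}\le\frac{1}{10t}.$$
The same holds for $\rw_{J-1}$.
The four bounds sum to at most $1/t$, because $t>10$.
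\end{claimproof}

\subsubsection{The Labels}

\begin{claim}\label{clm:label}
Condition on any value of $R_i$ that indicates success.
Then $J$ is a function of $\rv$ that is nondecreasing with respect to $\preceq$.
Moreover, $J$ is a function of $L_i(\rv)$.
\end{claim}

\begin{claimproof}
Let $\Lambda$ be the set of $k\in\{0,\dots,N\}$ for which $\{1,\dots,k\}$ contains exactly $\rho$ breaks.
This is an interval determined by the record, and $\rw_k\preceq\rw_{k'}$ for all $k\le k'$ in $\Lambda$.
On success $J$ is not a break, so $\Lambda$ contains $J-1$ and $J$.

Suppose the record says that $\ru\preceq\rv$.
Then $\rw_{J-1}\preceq\rv$.
If also $\rw_k\preceq\rv$ for some $k\in\Lambda$ with $k\ge J$, then $\ru\preceq\rw_J\preceq\rv$.
Convexity would put $\rw_J$ on $\pi$, contrary to success.
Therefore
$$J=1+\max\{k\in\Lambda:\rw_k\preceq\rv\}.$$
Otherwise $\rv\preceq\ru$, since both nodes lie on $\pi$.
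The symmetric argument, with $\rw_{J-1}$ in place of $\rw_J$, gives
$$J=\min\{k\in\Lambda:\rv\preceq\rw_k\}.$$
Both expressions are nondecreasing in $\rv$.

For the second statement, call $k$ a \emph{crossing} of $\pi$ if $k-1,k\in\Lambda$, the node $\rw_k$ is not on $\pi$, and $\rw_{k-1}\preceq x\preceq\rw_k$ for some node $x$ of $\pi$.
The set of crossings depends only on the record and $\pi$, and it contains $J$.
Suppose that $k<k'$ are crossings, with witnesses $x$ and $x'$.
Then $x\preceq\rw_k\preceq\rw_{k'-1}\preceq x'$, so $\rw_k$ lies on $\pi$ by convexity, a contradiction.
Thus $J$ is the only crossing.
\end{claimproof}

\subsubsection{The Information in a Record}

Next we show that conditioning on the records changes the distribution of $\rv$ by only a bounded amount, however large $t$ is.

\begin{claim}\label{clm:info}
In experiment $i$ we have $H(J\mid R_i)\ge t-5$.
Moreover, $\sum_{i=1}^3 I(R_i;\rv)\le56$.
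\end{claim}

\begin{claimproof}
Let $(\ra,\ru,\rb)$ denote three consecutive states of the chain, and let $L=L_i(\ru)$.
By data processing, stationarity, and the Markov property,
$$I(W,J;\rv)\le I(\ra,\rb;L)\le I(\ra;L)+I(\rb;\ru\mid\ra)=I(\ra;L)+I(\ru;\rb)-I(\ra;\rb).$$
We have $I(\ru;\rb)=\iota(t)$.
The pair $(\ra,\rb)$ is a $(t-1)$-step, so $I(\ra;\rb)\ge\iota(t-1)$.
Hence $I(W,J;\rv)\le I(\ra;L)+5$.

Each index is a break with probability at most $2^{1-t}$, so $\mathbb{E}[\rho]\le2$.
Encoding $\rho$ in unary shows that $H(\rho)\le3$.
The part of the record other than $W$ thus has entropy at most $5$.
Since $J$ is independent of $W$, we get
$$H(J\mid R_i)\ge t-5\qquad\text{and}\qquad I(R_i,J;\rv)\le I(\ra;L)+10.$$

By Claim \ref{clm:label}, the pair $(R_i,\rv)$ determines $J$ whenever the record indicates success.
So Claim \ref{clm:success} gives $H(J\mid R_i,\rv)\le(1/t)\cdot t=1$.
Therefore
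$$I(R_i;\rv)=I(R_i,J;\rv)-H(J\mid R_i)+H(J\mid R_i,\rv)\le I(\ra;L_i(\ru))-t+16.$$
Finally, Lemma \ref{lem:extremal}(b) gives $\sum_iI(\ra;L_i(\ru))\le\beta(2t+5)\le3t+8$.
Summing over $i$ proves the claim.
\end{claimproof}

\begin{proof}[Proof of Lemma \ref{lem:exist}]
Couple the three experiments so that they share the node $\rv\sim\mu$ and are conditionally independent given $\rv$.
Write $J_i$ for the index in experiment $i$, let $R=(R_1,R_2,R_3)$, and let $R_{-i}$ be the two records other than $R_i$.
Conditional independence and Claim \ref{clm:info} give $I(R;\rv)\le56$.
They also give $I(J_i,R_i;R_{-i})\le I(\rv;R_{-i})\le56$, so $H(J_i\mid R)\ge t-61$.

Let $\nu_r$ be the distribution of $\rv$ given $R=r$, and consider
$$\KL{\nu_r}{\mu}+\sum_{i=1}^3\bigl(t-H(J_i\mid R=r)\bigr).$$
All four terms are nonnegative, and the mean of their sum is at most $56+3\cdot61=239$.
So the sum is at most $480$ with probability greater than $1/2$.
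All three experiments succeed with probability at least $1-3/t>1/2$.
Fix a value $r$ for which both events hold.

Let $\nu=\nu_r$ and $(X,Y,Z)=(J_1-1,J_2-1,J_3-1)$.
By Claim \ref{clm:label}, these are functions on the support of $\nu$ with properties (1) and (2) of Definition \ref{def:coord}.
Property (3) holds by the choice of $r$.

For property (4), let $Q$ be a function of $(X,Y,Z)$, so that $H(Q)\le3t$ under $\nu$.
Apply Lemma \ref{lem:extremal}(a) to $\nu$ conditioned on each value of $Q$, and average.
This gives
$$\sum_i\bigl(I(Q;L_i)+\KL{\nu_i}{\mu_i}\bigr)\le\beta\bigl(H(Q)+\KL{\nu}{\mu}\bigr)\le\tfrac32H(Q)+3\eps t+960.$$
The left side is at least $3H(Q)-\sum_iH(Q\mid L_i)$, and $3\eps t\le1$.
Rearranging, we obtain $3H(Q)\le2\sum_iH(Q\mid L_i)+1922$.
\end{proof}

\subsection{The Staircase Argument}\label{sec:stair}

We now prove Lemma \ref{lem:nonexist}.
Suppose we have a $(t,C)$-coordinate system, and let $K=8C+4$.
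For $0\le s\le t$, write $X_s$ for the number formed by the $s$ leading bits of the $t$-bit number $X$, and define $Y_s,Z_s$ likewise.
Properties (1) and (2) pass to these truncations, and property (3) shows that each has entropy at least $s-C$.

\subsubsection{Entropy Estimates}

The nodes with a given value of $L_3$ lie on one path.
By property (2), their pairs $(X_s,Y_s)$ form a chain in a $2^s\times2^s$ grid, and so take fewer than $2^{s+1}$ values.
The same applies to $L_1$ and $L_2$.
Together with property (1), this gives
\begin{equation}\label{eq:chain}
H(X_s,Y_s,Z_s\mid L_i)\le s+1\qquad(i=1,2,3).
\end{equation}

\begin{claim}\label{clm:entropy}
For every $s\le t$:
\begin{enumerate}[(a)]
\item $H(Y_s\mid L_1)$, $H(X_s\mid L_2)$, $H(X_s\mid L_3)$, and $H(Y_s\mid L_3)$ are at least $s-K$;
\item $H(X_s,Y_s)$ and $H(X_s,Z_s)$ are at least $2s-K$;
\item $H(Z_s\mid X_s,Y_s)\le K$.
\end{enumerate}
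\end{claim}

\begin{claimproof}
Write $H(Y_s\mid L_1)=s-a$ and $H(X_s\mid L_2)=s-b$, where $a,b\ge0$, and let $Q=(X_s,Y_s)$.
Then $H(Q)\ge H(X_s)+H(Y_s\mid L_1)\ge2s-C-a$, and similarly $H(Q)\ge2s-C-b$.
Averaging these bounds, and using property (4) and \eqref{eq:chain}, we get
$$3\Bigl(2s-C-\frac{a+b}{2}\Bigr)\le3H(Q)\le2(3s-a-b+1)+C.$$
Thus $a+b\le8C+4=K$, and $H(X_s,Y_s)\ge2s-5C-2$.
The other two pairs of coordinates are symmetric, which proves (a) and (b).

Property (4) for $Q=(X_s,Y_s,Z_s)$ gives $H(X_s,Y_s,Z_s)\le2s+2+C/3$.
Subtracting the bound on $H(X_s,Y_s)$ proves (c).
\end{claimproof}

\subsubsection{Choosing a Scale}

We fix several constants, each depending only on $C$.
Let $\theta=2^{-8(K+1)}$ and $\alpha=\theta^2/8$.
Choose an integer $r$ and a number $\eta\in(0,1)$ such that
$$2^{r/4}\ge\frac4\theta,\qquad\frac{6(K+2)}{r}\le\frac\alpha3,\qquad\frac{9(K+1)}{\log(1/\eta)}\le\frac\alpha3.$$
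Let $\delta=(\eta\theta/40)^2$ and $t_0=r\lceil2K/\delta\rceil$.
We assume $t>t_0$ and derive a contradiction.

For $h=0,r,2r,\dots,t_0-r$, consider the nonnegative quantity
\begin{equation}\label{eq:deficit}
\bigl(r-H(Y_{h+r}\mid L_1,Y_h)\bigr)+\bigl(r-H(X_{h+r}\mid L_2,X_h)\bigr).
\end{equation}
By the chain rule and Claim \ref{clm:entropy}(a), these quantities sum to at most $2K$.
Fix $h$ for which \eqref{eq:deficit} is at most $\delta$, and from now on let $s=h+r$.

A \emph{cell} is an element of $\{0,\dots,2^s-1\}^2$, and the cell of a node is its value of $(X_s,Y_s)$.
Cells are partially ordered coordinatewise.
The \emph{block} of a cell consists of the $h$ leading bits of both of its coordinates, so the block of a node is $B=(X_h,Y_h)$.
For a cell $c$ and an integer $z$, define
$$G_z(c)=4^s\Pr[(X_s,Y_s)=c,\ Z_s\le z],\qquad g_z(c)=G_z(c)-G_{z-1}(c).$$

\begin{claim}\label{clm:monotone}
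We can mark at most an $\eta$ fraction of the cells as \emph{uneven}, so that the following holds.
Let $c\le d$ be cells of the same block that agree in at least one coordinate, neither of them uneven.
Then $G_z(d)\le G_z(c)+\theta/10$ for every $z$.
\end{claim}

\begin{claimproof}
For a path $\pi$, let $\lambda(\pi,y)=\Pr[L_1=\pi,\ Y_s=y]$.
Let $\bar\lambda(\pi,y)$ be the average of $\lambda(\pi,y')$ over the $2^r$ values $y'$ that have the same $h$ leading bits as $y$.
Then $\KL{\lambda}{\bar\lambda}$ is the first term of \eqref{eq:deficit}.
Let $\Pi_x$ be the set of values of $L_1$ on which $X_s=x$, and define
$$e_1(x,y)=4^s\sum_{\pi\in\Pi_x}\bigl|\lambda(\pi,y)-\bar\lambda(\pi,y)\bigr|.$$
The average of $e_1$ over all cells is $\|\lambda-\bar\lambda\|_1$.
Define $e_2$ in the same way using $L_2$, with the roles of $X$ and $Y$ exchanged.
By Pinsker's inequality, the average of $e_1+e_2$ is at most $2\sqrt\delta=\eta\theta/20$.
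Mark a cell as uneven if $e_1+e_2>\theta/20$ there.
At most an $\eta$ fraction of the cells are marked.

Now let $c=(x,y)$ and $d=(x,y')$ lie in one block, with $y<y'$.
Consider the contribution of the nodes with $L_1=\pi$ to $G_z(d)-G_z(c)$, for one path $\pi\in\Pi_x$.
If none of these nodes in $d$ has $Z_s\le z$, the contribution is nonpositive.
Otherwise all of these nodes in $c$ have $Z_s\le z$, because by property (2) they precede those in $d$.
The contribution is then at most $4^s(\lambda(\pi,y')-\lambda(\pi,y))$.
Since $\bar\lambda(\pi,y)=\bar\lambda(\pi,y')$, summing over $\pi$ gives
$$G_z(d)-G_z(c)\le e_1(c)+e_1(d)\le\theta/10.$$
Cells that agree in the second coordinate are handled by $e_2$.
\end{claimproof}

\subsubsection{Finding a Stair}

Call a node with cell $c$ and with $Z_s=z$ \emph{typical} if $g_z(c)\ge\theta$ and $G_z(c)\le1/\theta$.

\begin{claim}\label{clm:typical}
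A random node is typical with probability at least $1/2$.
\end{claim}

\begin{claimproof}
Let $\omega(c)=4^s\Pr[(X_s,Y_s)=c]$.
For the cell $c$ and value $z$ of a random node, each of the following events has probability at most $1/8$.
\begin{itemize}
\item $\omega(c)<1/8$. This follows by summing over the $4^s$ cells.
\item $\omega(c)>1/\theta$. At most a $\theta$ fraction of cells have this property, so Claim \ref{clm:entropy}(b) and Lemma \ref{lem:rare} apply.
\item $g_z(c)/\omega(c)<2^{-8K}$. The variable $\log(\omega(c)/g_z(c))$ is nonnegative, and its mean is at most $K$ by Claim \ref{clm:entropy}(c).
\end{itemize}
If none of them occurs, then $g_z(c)\ge2^{-8K-3}\ge\theta$ and $G_z(c)\le\omega(c)\le1/\theta$.
\end{claimproof}

Sample $(L_3,B)$, and then sample two nodes $\rv,\rv'$ independently from $\nu$ conditioned on this value.
Each node has distribution $\nu$, and they have a common value $z$ of $Z_s$.
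Let $c=(x,y)$ and $c'=(x',y')$ be their cells, and let $d=(x,y')$ be the \emph{corner}.
All three cells belong to the block $B$.

\begin{claim}\label{clm:close}
With probability at least $\alpha$, both nodes are typical and $|G_z(c)-G_z(c')|\le\theta/2$.
\end{claim}

\begin{claimproof}
Divide $[0,1/\theta]$ into $2/\theta^2$ intervals of length $\theta/2$, and classify each typical node by the interval containing its value $G_z(c)$.
Let $\tau$ be the probability of being typical given $(L_3,B)$.
By conditional independence and the Cauchy--Schwarz inequality, both nodes are typical and in the same class with probability at least $\mathbb{E}[\tau^2]\cdot\theta^2/2$.
By Claim \ref{clm:typical}, this is at least $\theta^2/8=\alpha$.
\end{claimproof}

\begin{claim}\label{clm:corner}
With probability at least $1-2\alpha/3$, none of $c,c',d$ is uneven and $g_z(d)\le\theta/4$.
\end{claim}

\begin{claimproof}
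By Claim \ref{clm:entropy}(a) and \eqref{eq:chain},
\begin{equation}\label{eq:spread}
H(Y_s\mid L_3,B)\ge H(Y_s\mid L_3)-H(B\mid L_3)\ge(s-K)-(h+1)=r-K-1.
\end{equation}
The same bound holds for $X_s$.
The corner determines $B$, and its two coordinates are independent given $(L_3,B)$.
Hence
$$H(d)\ge H(B)+2(r-K-1)\ge2s-3K-2.$$
The cells $c$ and $c'$ each have entropy at least $2s-K$.
By Lemma \ref{lem:rare}, the probability that one of the three cells is uneven is at most $3(3K+3)/\log(1/\eta)\le\alpha/3$.

It remains to bound $g_z(d)$.
Call a pair $(x,z)$ \emph{heavy} if
$$\sum_{\tilde y}g_z(x,\tilde y)=4^s\Pr[X_s=x,\ Z_s=z]>2^{r/4}.$$
At most a $2^{-r/4}$ fraction of all pairs are heavy.
By Claim \ref{clm:entropy}(b) and Lemma \ref{lem:rare}, the pair belonging to $\rv$ is heavy with probability at most $4(K+1)/r$.

If that pair is not heavy, then at most $2^{r/4}\cdot4/\theta\le2^{r/2}$ values $\tilde y$ have $g_z(x,\tilde y)>\theta/4$.
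Were $y'$ uniform among the $2^r$ values allowed by the block of $\rv$, it would hit this set with probability at most $2^{-r/2}$.
By \eqref{eq:spread}, the true distribution of $(\rv,y')$ has divergence at most $K+1$ from that one.
So by Lemma \ref{lem:rare}, the probability that the pair is not heavy and yet $g_z(d)>\theta/4$ is at most $2(K+2)/r$.
In total, $\Pr[g_z(d)>\theta/4]\le6(K+2)/r\le\alpha/3$.
\end{claimproof}

\begin{proof}[Proof of Lemma \ref{lem:nonexist}]
Since $\alpha>2\alpha/3$, some outcome satisfies the conclusions of both Claim \ref{clm:close} and Claim \ref{clm:corner}.
The nodes $\rv,\rv'$ lie on a common path, so their cells are comparable.
Call the smaller cell $c^-$ and the larger one $c^+$.
Whichever way they are ordered, we have $c^-\le d\le c^+$, and $d$ shares a coordinate with each.
Applying Claim \ref{clm:monotone} twice,
\begin{align*}
G_z(c^+)&\le G_z(d)+\theta/10\\
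&=G_{z-1}(d)+g_z(d)+\theta/10\\
&\le G_{z-1}(c^-)+\theta/4+\theta/5\\
&=G_z(c^-)-g_z(c^-)+9\theta/20.
\end{align*}
Both nodes are typical, so $g_z(c^-)\ge\theta$.
Therefore $G_z(c^-)-G_z(c^+)\ge11\theta/20$.
This contradicts $|G_z(c)-G_z(c')|\le\theta/2$.
\end{proof}

\paragraph*{Disclosure of AI assistance.}
This manuscript, including its proofs, was produced by an AI model (Claude).
It has not been refereed or formally verified.

\begin{thebibliography}{99}

\bibitem{AB18}
A.~Abboud and G.~Bodwin.
Reachability preservers: New extremal bounds and approximation algorithms.
In \emph{SODA}, 2018.

\bibitem{ADMOS19}
B.~Aronov, V.~Dujmovi\'c, P.~Morin, A.~Ooms, and L.~F. Schultz Xavier da Silveira.
More Tur\'an-type theorems for triangles in convex point sets.
\emph{Electronic Journal of Combinatorics}, 26(1), 2019.

\bibitem{BHT23}
G.~Bodwin, G.~Hoppenworth, and O.~Trabelsi.
Bridge girth: A unifying notion in network design.
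In \emph{FOCS}, 2023.

\bibitem{BS26}
G.~Bodwin and L.~Samborska.
On the communication complexity of shortcut set computation.
arXiv:2611.08978, 2026.

\bibitem{CCE09}
E.~A. Carlen and D.~Cordero-Erausquin.
Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities.
\emph{Geometric and Functional Analysis}, 19, 2009.

\bibitem{CE06}
D.~Coppersmith and M.~Elkin.
Sparse sourcewise and pairwise distance preservers.
\emph{SIAM Journal on Discrete Mathematics}, 20(2), 2006.

\bibitem{CT06}
T.~M. Cover and J.~A. Thomas.
\emph{Elements of Information Theory}.
Wiley, second edition, 2006.

\bibitem{Fox11}
J.~Fox.
A new proof of the graph removal lemma.
\emph{Annals of Mathematics}, 174, 2011.

\bibitem{GGMT25}
W.~T. Gowers, B.~Green, F.~Manners, and T.~Tao.
On a conjecture of Marton.
\emph{Annals of Mathematics}, 201, 2025.

\bibitem{GL21}
W.~T. Gowers and J.~Long.
The length of an $s$-increasing sequence of $r$-tuples.
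\emph{Combinatorics, Probability and Computing}, 30, 2021.

\bibitem{HS84}
W.~Hamaker and S.~Stein.
Combinatorial packing of $R^3$ by certain error spheres.
\emph{IEEE Transactions on Information Theory}, 30, 1984.

\bibitem{Hesse03}
W.~Hesse.
Directed graphs requiring large numbers of shortcuts.
In \emph{SODA}, 2003.

\bibitem{Hochman14}
M.~Hochman.
On self-similar sets with overlaps and inverse theorems for entropy.
\emph{Annals of Mathematics}, 180, 2014.

\bibitem{HP18}
S.-E. Huang and S.~Pettie.
Lower bounds on sparse spanners, emulators, and diameter-reducing shortcuts.
In \emph{SWAT}, 2018.

\bibitem{JLS19}
A.~Jambulapati, Y.~P. Liu, and A.~Sidford.
Parallel reachability in almost linear work and square root depth.
In \emph{FOCS}, 2019.

\bibitem{KP22}
S.~Kogan and M.~Parter.
Beating matrix multiplication for $n^{1/3}$-directed shortcuts.
In \emph{ICALP}, 2022.

\bibitem{Loh15}
P.-S. Loh.
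Directed paths: From Ramsey to Ruzsa and Szemer\'edi.
arXiv:1505.07312, 2015.

\bibitem{RS78}
I.~Z. Ruzsa and E.~Szemer\'edi.
Triple systems with no six points carrying three triangles.
In \emph{Combinatorics (Keszthely, 1976)}, Colloq. Math. Soc. J\'anos Bolyai 18, 1978.

\bibitem{Stein67}
S.~K. Stein.
Factoring by subsets.
\emph{Pacific Journal of Mathematics}, 22, 1967.

\bibitem{Stein95}
S.~K. Stein.
Packing tripods.
\emph{The Mathematical Intelligencer}, 17(2), 1995.

\bibitem{Tiskin07}
A.~Tiskin.
Packing tripods: Narrowing the density gap.
\emph{Discrete Mathematics}, 307, 2007.

\end{thebibliography}

\appendix

\section{Reductions}\label{sec:reds}

\subsection{Reduction to triple nodes}

\begin{lemma}[Node splitting]\label{lem:split}
Suppose that every bridge-free system with $p$ paths has at most $F(p)$ triple nodes.
Then every bridge-free system with $n$ nodes and $p$ paths has size at most $2n+3F(p)$.
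\end{lemma}

\begin{proof}
Let $S$ be such a system, and let $\deg(v)$ be the number of paths containing $v$.
Divide these paths into $\lfloor\deg(v)/3\rfloor$ groups of three and at most one smaller group.
Give each group its own copy of $v$, and call the resulting system $S'$.

Identifying the copies maps walks in $G_{S'}$ to walks in $G_S$, and it is a bijection on edges.
A cycle in $G_{S'}$, or a second route between two nodes of a system path, would therefore give the same in $G_S$.
So $S'$ is bridge-free.
It has $\sum_v\lfloor\deg(v)/3\rfloor\ge(\|S\|-2n)/3$ triple nodes.
\end{proof}

\subsection{From path systems to reachability preservers}

\begin{proof}[Proof of Theorem \ref{thm:pres}]
Suppose $G$ has $n'$ strongly connected components.
In each component, keep an in-tree and an out-tree with a common root.
This uses at most $2(n-n')$ edges.
Contract the components, and let $G'$ be an edge-minimal reachability preserver of the resulting acyclic graph.
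Each edge of $G'$ can be realized by one edge of $G$, so it suffices to show that $|E(G')|\le2n'+O(p^{2-\eps})$.

By minimality, for each edge $e$ of $G'$ there is a reachable demand pair all of whose paths in $G'$ use $e$.
Assign $e$ to one such pair.
For each reachable pair, fix a path between its endpoints in $G'$, and list the tails of its assigned edges in their order along that path.
These lists form a path system $S$ with $n'$ nodes, at most $p$ paths, and size $|E(G')|$.
For a node $x$ on a list $\pi$, let $e_\pi(x)$ be the corresponding assigned edge.

We check that $S$ is bridge-free.
An edge $(x,x')$ of $G_S$ that belongs to $\pi$ corresponds to an $x\leadsto x'$ path in $G'$ beginning with $e_\pi(x)$.
In particular, $G_S$ is acyclic.
Suppose that $u$ precedes $v$ on the list $\pi$ of a pair $(s,t)$, and that $G_S$ has a $u\leadsto v$ path other than $\pi[u,v]$.
Let $x$ be the first node at which this path takes an edge belonging to another list $\pi'$.
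Then $x$ lies on $\pi$, and $G'$ has an $x\leadsto v$ path that begins with $e_{\pi'}(x)\ne e_\pi(x)$.

Extend it by an $s\leadsto x$ path and a $v\leadsto t$ path.
Since $G'$ is acyclic, the result visits $x$ only once, and so it avoids $e_\pi(x)$.
This contradicts the assignment of $e_\pi(x)$ to $(s,t)$.
Hence $S$ is bridge-free, and Theorem \ref{thm:main} gives the required bound.
The last statement of the theorem holds because $(1/2+\eps/4)(2-\eps)<1$.
\end{proof}

\subsection{From path systems to tripod packings}

\begin{proof}[Proof of Theorem \ref{thm:tripod}]
Let $A\subseteq[M]^3$ be pairwise $2$-comparable.
If two elements of $A$ agree in one coordinate, then one of them is strictly smaller in both remaining coordinates.
So for each $i\in\{1,2,3\}$ and $a\in[M]$, the elements whose $i$-th coordinate is $a$ can be listed as a sequence $\pi_{i,a}$ along which the other two coordinates strictly increase.
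These sequences form a path system on $A$ with at most $3M$ paths and size $3|A|$.

Every edge of this system preserves one coordinate and increases the other two, so there are no cycles.
A route between two nodes of $\pi_{i,a}$ must keep coordinate $i$ equal to $a$, so it can use only edges of $\pi_{i,a}$.
The system is therefore bridge-free.
Theorem \ref{thm:main} gives $3|A|\le2|A|+O(M^{2-\eps})$, and so $|A|=O(M^{2-\eps})$.
\end{proof}

\end{document}
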